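\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{array,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\im}{\operatorname{Im}}
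\newcommand{\re}{\operatorname{Re}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\lm}{{\vdash}}
\newcommand{\rmk}{{\dashv}}
\newcommand{\stage}[2]{\fbox{\parbox{0.52\textwidth}{\centering\strut#1\\ \itshape#2\strut}}}

\title{Structural stability of polynomial vector fields is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that structural stability is algorithmically undecidable for polynomial
vector fields with rational coefficients and bounded degree, on the sphere or the
ball of any dimension $N\ge8$. So are Axiom~A, $\Omega$-stability and the
Morse--Smale property.

The proof determines all bifurcation sets of pencils on these spheres: a subset of
$[0,1]$ is the set of parameters $a$ at which some rational pencil $X_0+aX_1$ is
structurally unstable if and only if it is effectively closed. In a larger fixed
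dimension, structural stability is undecidable already for quadratic fields.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We study the following property of a vector field on a compact manifold $M$. If $M$
has a boundary, all fields are required to point strictly inwards along it.

\begin{definition}[Structural stability]\label{def:ss}
A $C^1$ vector field $X$ on $M$ is \emph{structurally stable} if, for every field
$Y$ sufficiently $C^1$-close to $X$, some homeomorphism of $M$ carries the oriented
orbits of $X$ onto those of $Y$.
\end{definition}

\noindent The notion goes back to Andronov and Pontryagin~\cite{AP37}, and on
orientable surfaces it was characterized by Peixoto~\cite{Pei62}. On closed
manifolds of any dimension, the theorems of Robinson~\cite{Rob75} and
Hayashi~\cite{Hay97} identify it with Smale's Axiom~A~\cite{Sma67} together with
strong transversality. These conditions concern the infinite past and future of
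every orbit, and they leave the following question unanswered.

\begin{quote}\itshape
Can one tell, by an algorithm applied to its rational coefficients, whether a
polynomial vector field is structurally stable? Can one tell whether its
nonwandering set is hyperbolic?
\end{quote}

Decision problems of this kind were raised by Arnold~\cite{Arn76} for the stability
of an equilibrium, and by Carleson~\cite{Car91} and Smale~\cite[Problem~14]{Sma98}
for chaos. Negative answers are known for equations involving transcendental
elementary functions~\cite{dCD91}, and for real parameters in the Blum--Shub--Smale
model~\cite{AM04}. Single orbits of polynomial fields can simulate Turing
machines~\cite{GCB08}, also on spheres~\cite{CMP22}. In 2026, Korda~\cite{Kor26}
proved that Lyapunov stability is undecidable for homogeneous polynomial fields, and
Shevchenko, Liu and Liu~\cite{SLL26} did the same for global asymptotic stability.
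These theorems do not answer the question above, since a homogeneous field of degree
greater than one has a degenerate equilibrium. In the positive direction, the basins
of structurally stable planar fields are computable~\cite{GZ23}. To our knowledge,
the question has remained open even when dimension and degree are part of the input.
We answer it with both fixed.

Let $\Sph^N\subset\R^{N+1}$ be the unit sphere and $\Ball^N\subset\R^N$ the closed
unit ball. A \emph{polynomial field on $\Sph^N$} is a polynomial field on $\R^{N+1}$
tangent to the sphere. A \emph{polynomial field on $\Ball^N$} is one on $\R^N$ that
points strictly inwards along $\partial\Ball^N$. A field is \emph{over $\Q$} if its
coefficients are rational.

\begin{mainthm}
Let $N\ge8$, and let $M$ be $\Sph^N$ or $\Ball^N$. There is an integer $D$ for which
structural stability is undecidable among the polynomial fields on $M$ over $\Q$ of
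degree at most $D$. The same is true of $\Omega$-stability, Axiom~A, hyperbolicity
of the nonwandering set, and the Morse--Smale property.
\end{mainthm}

We deduce this from a more precise statement. A set $C\subset[0,1]$ is
\emph{effectively closed} if $C=[0,1]\setminus\bigcup_{j\ge1}I_j$ for a computable
sequence of open, possibly empty, intervals $I_j$ with rational endpoints. We call a
field on a ball \emph{simple} if it has a hyperbolic sink that attracts every point.
A field on a sphere is \emph{simple} if it has a hyperbolic source, and a hyperbolic
sink that attracts every point other than this source.

\begin{theorem}[Bifurcation sets]\label{thm:pencil}
Let $N\ge8$, let $M$ be $\Sph^N$ or $\Ball^N$, and let $C\subset[0,1]$ be
effectively closed. There is a family of polynomial fields on $M$,
\[
  X_{a,\varepsilon}=X_0+aX_1+\varepsilon X_2,\qquad (a,\varepsilon)\in[0,1]^2,
\]
with $X_0,X_1,X_2$ over $\Q$, such that:
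\begin{itemize}
\item[(S)] if $a\notin C$ or $\varepsilon>0$, then $X_{a,\varepsilon}$ is simple,
  hence structurally stable;
\item[(U)] if $a\in C$, then $X_{a,0}$ is not structurally stable, and its
  nonwandering set is not hyperbolic.
\end{itemize}
Conversely, for any polynomial fields $X_0,X_1$ over $\Q$ on a sphere, the set of
$a\in[0,1]$ for which $X_0+aX_1$ is not structurally stable is effectively closed.
\end{theorem}

\begin{remark}[Choice of topology]
The fields in (S) withstand all $C^1$-small perturbations, while the phase portraits
in (U) are changed by adding $\varepsilon X_2$. The Main Theorem therefore also
holds if stability is defined by $C^r$ perturbations, by analytic ones, or by
polynomial ones of degree at most $D$.
\end{remark}

\begin{remark}[A non-computable first bifurcation]
Let $a_*\in(0,1)$ be a non-computable limit of a computable increasing sequence of
rationals, and take $C=[a_*,1]$. Then $X_0+aX_1$ is a north--south field for
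$0\le a<a_*$, and it loses structural stability exactly at $a_*$.
\end{remark}

\begin{remark}[Dimension and degree]
For linear fields near the origin, structural stability is a decidable condition on
eigenvalues. Section~\ref{sec:quadratic} shows that degree two suffices for
undecidability if the dimension is large. We make no claim about $N\le7$, and we
have not estimated $D$.
\end{remark}

\subsection*{Proof outline}

We modify a north--south flow so that orbits are held back for as long as they
follow a run of a certain Turing machine. The machine measures the parameter $a$ and
searches for evidence that $a\notin C$. The outcome is
\begin{equation}\label{eq:goal}
  \text{some orbit is held back forever}\iff a\in C\text{ and }\varepsilon=0 .
\end{equation}

\paragraph{No recurrence may be left over.} The usual simulations by polynomial
differential equations store the tape in unbounded variables. After compactification
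they acquire a degenerate invariant set at infinity, which is there whether or not
the machine halts. This is incompatible with (S). We need a simulation in a compact
region, at a speed bounded from below, from which \emph{every} orbit escapes when
$a\notin C$. This includes the orbits that start from meaningless configurations.

\paragraph{The tape must be stored exactly.} In a compact region, distant tape cells
occupy arbitrarily small scales, and any approximation error destroys them. We store
each half of the tape as a solution of a fixed Fuchsian equation, and push and pop
symbols by analytic continuation along loops. The result depends only on the
homotopy classes of the loops. The mechanism that chooses the loops can thus be
replaced by a polynomial approximation at no cost in accuracy.

\begin{figure}[t]
\centering\small
\setlength{\fboxsep}{5pt}
\begin{tabular}{@{}c@{\hspace{1em}}l@{}}
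\stage{effectively closed set $C$}{$a\in C$ and $\varepsilon=0$} & \\
$\Big\downarrow$ & \S\ref{sec:machine}: recursive calls\\
\stage{Turing machine $U$ with a read-only track}
      {some infinite run has bounded balance} & \\
$\Big\downarrow$ & \S\ref{sec:flow}: monodromy\\
\stage{polynomial field $P_{a,\varepsilon}$ on $\R^7$}
      {some forward orbit stays in $K$} & \\
$\Big\downarrow$ & \S\ref{sec:trap}: radial trap\\
\stage{polynomial field $X_{a,\varepsilon}$ on $\Sph^8$ or $\Ball^8$}
      {not structurally stable} &
\end{tabular}
\caption{The stages of the construction. The four conditions in italics are
equivalent.}
\label{fig:stages}
\end{figure}

\subsection*{Roadmap}

Figure~\ref{fig:stages} shows the three steps. We begin with the last one, since it
dictates what the other two must deliver: Section~\ref{sec:trap} reduces structural
stability to escape from a compact set. Section~\ref{sec:machine} constructs the
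machine, and Section~\ref{sec:flow} turns it into a polynomial flow.
Section~\ref{sec:proof} combines the steps. Section~\ref{sec:converse} proves the
converse part of Theorem~\ref{thm:pencil}. It is the only section that uses deep
results of hyperbolic dynamics, and the Main Theorem does not depend on it.

\paragraph{Earlier techniques.} The machine follows the recursive scheme of
Hooper~\cite{Hoo66}; see also~\cite{KO08}. Jeandel~\cite{Jea12} combined that scheme
with a read-only track and effective subshifts. We prove the version that we need in
full. Hooper's theorem was applied to global properties of piecewise affine maps
in~\cite{BBKT01}. Coding a tape by affine contractions is classical~\cite{Moo91}, as
is a clock that alternates two phases~\cite{Bra95}. Formula~\eqref{eq:A} is the
tangential part of the projective lift in~\cite{Kor26}. An undecidable problem about
trajectories obeying constraints also occurs as a step in~\cite{SLL26}, where it is
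derived from Diophantine equations.

\subsection*{Conventions}

A \emph{forward orbit} is a solution defined for all $t\ge0$. The nonwandering set of
$X$ is $\Omega(X)$; it contains every $\omega$-limit set. A compact invariant set is
\emph{hyperbolic} if over it the tangent bundle splits invariantly as
$E^s\oplus\R X\oplus E^u$, with $E^s$ exponentially contracted in forward time and
$E^u$ in backward time. The imaginary unit is $\ii$, and $\CC$ is identified with
$\R^2$. We use the Stone--Weierstrass theorem in the following form: on a compact
subset of $\R^n$, polynomials over $\Q$ are uniformly dense among continuous
functions.

\section{Structural stability as escape: the radial trap}\label{sec:trap}

\begin{definition}[Holding and leaking]\label{def:hold}
Let $K\subset O\subset\R^{N-1}$, with $K$ compact and $O$ open. A field $P$ on
$\R^{N-1}$ \emph{holds} if one of its forward orbits lies in $K$. It \emph{leaks} if
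none of its forward orbits lies in a compact subset of $O$.
\end{definition}

Nothing is assumed about $P$ outside $O$. An orbit that has left $O$ may come back,
blow up, or settle on some other invariant set. We will embed $P$ so that none of
this creates recurrence. First we recall a classical fact.

\begin{lemma}\label{lem:simple}
A simple field is structurally stable.
\end{lemma}

\begin{proof}
Let $X$ be simple. Around the sink take a small sublevel set $B$ of a quadratic
Lyapunov function, and on the sphere take a similar set $B'$ around the source. If
$Y$ is $C^1$-close to $X$, then $B$ contains a hyperbolic sink of $Y$ that attracts
all of $B$, and likewise for $B'$ in backward time. By compactness, all points
outside $\intr B'$ enter $\intr B$ within a bounded time, under $X$ and hence under
$Y$. So $Y$ is simple. Put $S=\partial B$ on the sphere and $S=\partial M$ on the
ball. Each nonconstant maximal orbit of either field meets $S$ exactly once. The map
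$\varphi^X_t(p)\mapsto\varphi^Y_t(p)$, $p\in S$, extends continuously to the
equilibria and conjugates the flows.
\end{proof}

\subsection*{Height and direction}

We treat the sphere and the ball together, using a coordinate $y\in\R^N$, a
\emph{height} $\eta$ and a \emph{vertical field} $E$:
\begin{align*}
  \Sph^N&=\{(y,\eta):|y|^2+\eta^2=1\}, & E&=(-\eta y,\,|y|^2);\\
  \Ball^N&=\{y:|y|\le1\},\quad \eta=1-|y|^2, & E&=-y/2 .
\end{align*}
In both cases $E$ preserves the direction of $y$ and satisfies $d\eta(E)=|y|^2$. The
\emph{poles} are the points with $y=0$. The north pole $\eta=1$ is a hyperbolic sink
of $E$. On the sphere there is also a south pole $\eta=-1$, a hyperbolic source.

Write $y=(y',z)\in\R^{N-1}\times\R$, and put $\pr(y)=y'/z$ where $z>0$. Then
\begin{equation}\label{eq:z}
  z=|y|\big/\sqrt{1+|\pr(y)|^2}.
\end{equation}
Given a polynomial field $P$ on $\R^{N-1}$ and an integer $\ell\ge\max\{1,\deg P\}$,
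define
\begin{equation}\label{eq:A}
  \hat P(y)=\bigl(z^\ell P(y'/z),\,0\bigr),\qquad
  A_P(y)=|y|^2\hat P(y)-\langle y,\hat P(y)\rangle\,y .
\end{equation}
The field $A_P$ is polynomial, linear in $P$, homogeneous of degree $\ell+2$ and
orthogonal to $y$. We regard it as a field on $M$ that preserves $\eta$. For any
function $\psi$ on $M$, the solutions of $X=\psi E+A_P$ satisfy
\begin{equation}\label{eq:chart}
  \dot\eta=\psi\,|y|^2,\qquad
  \frac{d}{dt}\pr(y)=|y|^2z^{\ell-1}P\bigl(\pr(y)\bigr)\quad\text{where }z>0 .
\end{equation}
Thus the direction follows $P$, slowed down by a factor in $(0,1]$, and $\psi$
controls the height.

\begin{proposition}[Radial trap]\label{prop:trap}
Let $P_{a,\varepsilon}=P_0+aP_1+\varepsilon P_2$, where the $P_j$ are polynomial
fields over $\Q$ on $\R^{N-1}$, and let $K\subset O$ be as in
Definition~\ref{def:hold}. There is a family
$X_{a,\varepsilon}=X_0+aX_1+\varepsilon X_2$ of polynomial fields on $M$, with the
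$X_j$ over $\Q$, such that the following hold for all $(a,\varepsilon)\in[0,1]^2$.
\begin{itemize}
\item[(i)] The poles are equilibria. If $P_{a,\varepsilon}$ leaks, then
  $X_{a,\varepsilon}$ is simple.
\item[(ii)] If $P_{a,\varepsilon}$ holds, then $\Omega(X_{a,\varepsilon})$ contains
  a nonempty compact invariant set $\Lambda$ that avoids the poles.
\item[(iii)] If, in addition, $\alpha(P_{a,\varepsilon})=0$ for some smooth, closed,
  nowhere vanishing $1$-form $\alpha$ on $O$, then $\Lambda$ is not hyperbolic.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $\rho>0$ such that $K'=\{x:\dist(x,K)\le2\rho\}$ lies in $O$. Choose
$\delta>0$ such that $\delta|P_{a,\varepsilon}|\le\rho$ on $K'$ for all parameters.
Define the open \emph{trap} $T$ and the compact \emph{lid} $L\subset T$ by
\[
  T=\bigl\{\tfrac38<\eta<\tfrac58,\ z>0,\ \dist(\pr(y),K)<\rho\bigr\},\qquad
  L=\bigl\{\eta=\tfrac12,\ z>0,\ \pr(y)\in K\bigr\}.
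\]
The compact sets $L$ and $M\setminus T$ are disjoint, so there is a polynomial
$\psi$ over $\Q$ with
\[
  \psi<0\ \text{ on }L,\qquad \psi>4/\delta\ \text{ on }M\setminus T .
\]
Put $X_{a,\varepsilon}=\psi E+A_{P_{a,\varepsilon}}$, with one $\ell$ for the whole
family. We drop the parameters from the notation. On the boundary of the ball
$\dot\eta>0$, so $X$ points inwards. At a pole, $A_P$ vanishes to order at least
three and $\psi>0$. So the poles are hyperbolic equilibria of the same type as for
$E$.

\emph{(i)} Consider an orbit other than a pole. Outside $T$ its height increases
strictly. If it ever reaches $\eta\ge\frac58$, it converges to the north pole.
Suppose it never does. Then $\frac14\le\eta<\frac58$ from some time on. In this band
$|y|^2\ge\frac14$, so $\dot\eta>1/\delta$ outside $T$. The orbit must therefore
visit $T$ during every later time interval of length $\delta$.

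At such a visit $\dist(\pr(y),K)<\rho$. As long as $\pr(y)\in K'$, the coordinate
$z$ is bounded below by~\eqref{eq:z}, and $\pr(y)$ moves with speed at most
$\rho/\delta$ by~\eqref{eq:chart}. So $z>0$ and $\pr(y)\in K'$ for a time $\delta$
after each visit, and hence forever. The factor $|y|^2z^{\ell-1}$ stays bounded
below, so $\pr(y)$ traces a whole forward orbit of $P$ inside $K'$. This is
impossible if $P$ leaks.

\emph{(ii)} Let the forward orbit of $x_0$ lie in $K$. Start $X$ at the point with
$\eta=\frac38$, $z>0$ and $\pr(y)=x_0$. The solution cannot leave the compact set
\[
  \bigl\{\tfrac14\le\eta\le\tfrac12,\ z>0,\ \pr(y)\in K\bigr\}.
\]
Indeed, its direction follows the orbit of $x_0$, we have $\dot\eta<0$ on the lid,
and $\dot\eta>0$ where $\eta=\frac14$. Let $\Lambda$ be its $\omega$-limit set.

\emph{(iii)} The map $\pr$ is a submersion, so $\beta=\pr^*\alpha$ is a closed,
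nowhere vanishing form near $\Lambda$. By~\eqref{eq:chart}, $\beta(X)=0$. By
Cartan's formula, $\beta$ is invariant under the flow along $\Lambda$. As it is
bounded on $\Lambda$, it vanishes on every vector whose forward or backward images
tend to zero. A hyperbolic splitting would therefore force $\beta=0$ on $\Lambda$.
\end{proof}

It remains to find a family $P_{a,\varepsilon}$ on $\R^7$ that holds when $a\in C$
and $\varepsilon=0$, and leaks otherwise.

\section{The discrete part: a machine that calls itself}\label{sec:machine}

Fix an effectively closed set $C=[0,1]\setminus\bigcup_jI_j$.

Our Turing machines have one tape, indexed by $\Z$, and move the head by one cell at
every step. Cell $p$ holds a \emph{bit} $d_p\in\{0,1\}$, which is never changed, and
a work symbol. A \emph{run} may start in any state and on any tape, even one with
infinitely many nonblank work symbols. For $a\in[0,1]$ define
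$\Theta_a\colon\Z\to\R$ by
\[
  \Theta_a(0)=0,\qquad \Theta_a(p+1)-\Theta_a(p)=d_p-a .
\]
The \emph{balance} of a run with head positions $p_0,p_1,\dots$ is the sequence
$\Theta_a(p_j)+\varepsilon j$. The machine has no access to $a$ or $\varepsilon$. It
is the flow that will keep track of the balance.

\begin{proposition}\label{prop:machine}
There is a machine $U$ with the following properties, for all
$(a,\varepsilon)\in[0,1]^2$.
\begin{itemize}
\item[(a)] If $a\in C$, then $U$ has an infinite run on a tape with
  $|\Theta_a|\le1$.
\item[(b)] If some infinite run of $U$ has bounded balance, then $a\in C$ and
  $\varepsilon=0$.
\end{itemize}
\end{proposition}

\subsection*{Testing a frequency}

A \emph{sweeper} is a deterministic finite automaton that maintains a word over a
finite alphabet $\Gamma$ with a blank letter. The word is initially empty. In each
\emph{round} the sweeper crosses the word from left to right, rewriting it letter by
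letter. At the right end it receives one input bit and appends one letter. It then
crosses back without writing. It may \emph{reject} at any moment. We call it
\emph{$k$-sparse} if, on every input, the word never has more than $k$ nonblank
letters.

A string of bits is \emph{$(a,B)$-balanced} if, for every $n$, each of its blocks of
$n$ consecutive bits has sum within $B$ of $na$.

\begin{lemma}\label{lem:sweeper}
For some $k$ there is a $k$-sparse sweeper such that:
\begin{itemize}
\item[(i)] if $a\in C$, it rejects no $(a,1)$-balanced input;
\item[(ii)] if $a\in[0,1]\setminus C$ and $B>0$, there is $T$ such that it rejects
  every $(a,B)$-balanced input within $T$ rounds.
\end{itemize}
\end{lemma}

\begin{proof}
Take $k$ pebbles, and let a letter be a set of pebbles, the empty set being blank.
In the first round all pebbles are put on the new letter. On its way left the sweeper
finds out which pebbles share a letter. On its way right it can advance any chosen
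pebbles by one place. The lead of one pebble over another is then a counter: it is
incremented by advancing the first, decremented by advancing the second, and it is
zero when the two coincide. So the sweeper can run a counter machine at one
instruction per round. An instruction may test all counters for zero, consult the
latest bit, and change each counter by at most one. Such machines can carry out any
algorithm~\cite{Min67}.

We use the following program. At stage $n=1,2,\dots$ it counts the number $s_n$ of
ones among $n$ consecutive input bits. Then, ignoring the input, it checks whether
$[\frac{s_n-1}n,\frac{s_n+1}n]$ is contained in one of $I_1,\dots,I_n$, and rejects
if so.

In case (i) this interval always contains $a$, so there is no rejection. In case
(ii), choose $j$ with $a\in I_j$, and $n\ge j$ with
$[a-\frac{B+1}n,a+\frac{B+1}n]\subset I_j$. The program rejects at stage $n$ at the
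latest. The duration of the first $n$ stages depends only on $s_1,\dots,s_n$, so it
is bounded.
\end{proof}

\subsection*{Calling the test wherever there is room}

A machine that merely simulated the sweeper would have useless infinite runs. For
example, it could search forever for the end of the word. We prevent this by starting
a fresh copy of the sweeper in every blank stretch that the head meets.

A \emph{pass state} $q$ consists of a direction (left or right), a phase
(\emph{grow} or \emph{shrink}), a state of the sweeper, and a \emph{tally} in
$\{0,\dots,k\}$. The work symbols of $U$ are the letters of $\Gamma$ and the
\emph{markers}: a right marker $\rmk$, and a left marker $\lm_q$ for each pass state
$q$. ``Blank'' refers to the work symbol.

An \emph{ordinary step}, on a cell holding a letter of $\Gamma$, is the following.
If the letter is not blank, raise the tally, and halt if it would exceed $k$. In the
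phase grow, let the sweeper process the letter; in the phase shrink, leave the letter
alone. Then move one cell in the current direction. A leftward ordinary step never
writes. The machine halts whenever the sweeper rejects.

In pass state $q$, the machine $U$ acts as follows.
\begin{enumerate}
\item \emph{On a letter of $\Gamma$.} If this cell and its right neighbour are both
  blank, make a \emph{call}: write $\lm_q\,\rmk$ on the two cells, put the head on
  $\rmk$, and enter the pass state (right, grow, initial state of the sweeper, $0$).
  Otherwise make an ordinary step.
\item \emph{On a left marker, heading left.} Reset the tally, reverse direction and
  move one cell.
\item \emph{On $\rmk$, heading right.} We call this a \emph{turn}. There are three
  cases.
  \begin{itemize}
  \item If the phase is grow and the right neighbour is blank, give the bit of the
    present cell to the sweeper. Replace $\rmk$ by the letter that it appends, and
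    write $\rmk$ on the right neighbour.
  \item Otherwise, if the left neighbour is not a left marker, set the phase to
    shrink, replace $\rmk$ by a blank, and write $\rmk$ on the left neighbour.
  \item Otherwise the left neighbour is some $\lm_{q'}$. Then \emph{return}: replace
    both markers by blanks, enter state $q'$ on the cell of $\lm_{q'}$, and make an
    ordinary step there.
  \end{itemize}
  In the first two cases, reset the tally and continue, heading left, from the cell
  to the left of the new $\rmk$.
\item \emph{On any other marker.} Halt.
\end{enumerate}
Each rule is implemented by a bounded sequence of elementary steps. A run that starts
in the middle of such a sequence halts or reaches the beginning of a rule in bounded
time, and we ignore this initial part.

The \emph{room} of a call made at cell $p$ is the number $n\in\{2,3,\dots,\infty\}$
of consecutive blank cells $p,p+1,\dots$ just before the call.

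\begin{lemma}[Calls]\label{lem:call}
Consider a call at $p$ with room $n$, in any run. One of two things happens.
\begin{itemize}
\item[(i)] The machine halts because, for some $p'\ge p$, the sweeper started afresh
  rejects the input $d_{p'+1}d_{p'+2}\dots$
\item[(ii)] The call performs the first $n-2$ rounds of the sweeper on
  $d_{p+1}d_{p+2}\dots$ without rejection. In round $j$ the head visits $p+j$ and
  then $p$. If $n<\infty$, the call then returns, and its total effect is that of
  one ordinary step at $p$.
\end{itemize}
\end{lemma}

\begin{proof}
Use induction on $n$, treating $n=\infty$ last. A call made between the two markers
of our call has a finite room smaller than $n$. By induction it leads to (i) or acts
as an ordinary step, so we may replace it by that step. The rules then simulate the
sweeper, with its word between the markers. In round $j$ the right marker moves from
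$p+j$ to $p+j+1$. This is possible exactly when $j\le n-2$. Sparsity keeps the tally
at most $k$.

If $n$ is finite, the next turn finds cell $p+n$ nonblank and changes the phase to
shrink. From then on letters are only deleted, so the tally still stays at most $k$.
The right marker retreats by one cell per turn and leaves blanks behind. When it is
at $p+1$, the call returns with the tape and the pass state restored.
\end{proof}

\begin{lemma}[Large calls are unavoidable]\label{lem:large}
For every $\rho$, each infinite run of $U$ makes a call with room greater than
$\rho$.
\end{lemma}

\begin{proof}
Suppose that all calls of an infinite run have room at most $\rho$, where
$\rho\ge2$. By Lemma~\ref{lem:call} they all return. Replace each outermost call by
the equivalent ordinary step. Returns may still occur in what remains, since the
initial tape can contain markers. A \emph{pass} is a maximal sequence of ordinary
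steps not interrupted by rule~2 or by a turn.

\emph{Step 1: passes are finite, and leftward passes are short.} A pass reads at most
$k$ nonblank letters. An infinite rightward pass would thus reach an infinite blank
stretch and make a call with infinite room. A leftward pass writes nothing. If it
crossed $\rho+1$ consecutive blanks, it would make a call with room greater than
$\rho$ on the leftmost of them. So leftward passes have length at most
$(k+1)(\rho+1)$. In particular there are infinitely many turns.

\emph{Step 2: there are infinitely many returns.} In the absence of returns the head
shuttles between a fixed left marker and a moving right marker. Their distance
increases by one at each turn in the phase grow, and decreases by one in the phase
shrink. Step~1 limits the growth, and only a return can change the phase back to
grow. So another return must occur.

\emph{Step 3: the markers in use move apart.} For $j\ge2$, let $r_j$ be the cell of
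the first turn after the $(j-1)$-st return, and let $l_j$ be the cell of the left
marker erased by the $j$-th return. Between these two events the right marker travels
by unit steps from $r_j$ to $l_j+1$. It blanks each cell from which it retreats.
After the $j$-th return, therefore, $[l_j,r_j]$ contains no marker, and a pass starts
at $l_j$.

Whatever the direction of this pass, the next turn takes place at the nearest marker
to the right of $l_j$. Hence $r_{j+1}>r_j$. The leftward pass following that turn
runs to the nearest marker to the left of $l_j$. Since the machine does not halt,
this is a left marker, and it is the one erased by the next return. Hence
$l_{j+1}<l_j$. This pass has length at least $r_{j+1}-l_{j+1}-2$, which tends to
infinity with $j$. This contradicts Step~1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:machine}]
(a) Put $d_p=\lfloor(p+1)a\rfloor-\lfloor pa\rfloor$. Then
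$\Theta_a(p)=\lfloor pa\rfloor-pa\in(-1,0]$, so the bits are $(a,1)$-balanced. Start
in any pass state with all work symbols blank. The machine makes a call with infinite
room. By Lemma~\ref{lem:sweeper}(i) and Lemma~\ref{lem:call}, it runs forever.

(b) Suppose $|\Theta_a(p_j)+\varepsilon j|\le B$ for all $j$. By
Lemmas~\ref{lem:call} and~\ref{lem:large}, for every $n$ some call, at a cell $p$
depending on $n$, performs $n$ rounds without rejection. The head is on $p$ at $n$
different times. Comparing the balance at the first and last of them gives
$\varepsilon(n-1)\le2B$. Hence $\varepsilon=0$, and $|\Theta_a|\le B$ on all visited
cells. These include $p+1,\dots,p+n$. So $d_{p+1}\dots d_{p+n-1}$ is an
$(a,2B)$-balanced input that survives $n-1$ rounds. As $n$ is arbitrary,
Lemma~\ref{lem:sweeper}(ii) gives $a\in C$.
\end{proof}

\section{Exact simulation by monodromy}\label{sec:flow}

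\subsection*{A Fuchsian equation as a stack}

Consider the linear equation
\begin{equation}\label{eq:fuchs}
  (1-Z^2)\frac{dx}{dZ}=1-2\ii Zx,\qquad Z\in\CC\setminus\{\pm1\}.
\end{equation}
Analytic continuation along a loop based at $0$ transforms the value $x(0)$ by an
invertible affine map, the \emph{monodromy} of the loop. This map depends only on the
homotopy class of the loop.

\begin{lemma}\label{lem:monodromy}
There is $c\in\CC\setminus\{0\}$ such that, in the coordinate $\sigma=x(0)/c$, the
counterclockwise circles $|Z\mp1|=1$ have the monodromies
\[
  g_\pm(\sigma)=\pm1+\lambda(\sigma\mp1),\qquad \lambda=\exp(-2\pi).
\]
\end{lemma}

\begin{proof}
The series $x_+=\sum_{n\ge0}c_n(Z-1)^n$ solves~\eqref{eq:fuchs} if $2\ii c_0=1$ and
$2(\ii-n)c_n=(n-1-2\ii)c_{n-1}$ for $n\ge1$. It converges for $|Z-1|<2$. The function
$x_-(Z)=-x_+(-Z)$ is a solution on $|Z+1|<2$. Put $c=x_+(0)$, so that
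$x_\pm(0)=\pm c$. Near $0$, any solution differs from $x_\pm$ by a multiple of
$(1-Z^2)^{\ii}$, and either circle multiplies this function by $\lambda$. So the
monodromies are $x(0)\mapsto\pm c+\lambda(x(0)\mp c)$.

If $c=0$, then $x_+$ and $x_-$ agree on the intersection of their discs. They define
a solution $\sum b_nZ^n$ with $b_0=0$ that is holomorphic for $|Z|<\sqrt3$. But
\eqref{eq:fuchs} gives $b_1=1$ and $(n+1)b_{n+1}=(n-1-2\ii)b_{n-1}$ for $n\ge1$, so
the radius of convergence is $1$. Hence $c\ne0$.
\end{proof}

Let $\Delta=\{|\sigma|\le2\}$. The maps $g_\pm$ send $[-1,1]$ into itself and send
$\Delta$ onto two disjoint subsets of $\Delta$. Assign to the tape symbols $b$ of $U$
(a bit together with a work symbol) distinct words of equal length in the letters
$\pm$, and let $g_b$ be the corresponding compositions. Then
\begin{equation}\label{eq:disjoint}
  \text{the sets }g_b(\Delta)\text{ are pairwise disjoint subsets of }\Delta,
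\end{equation}
and each of $g_b$ and $g_b^{-1}$ is the monodromy of a loop. A half-tape
$b_1b_2\dots$, read away from the head, has the \emph{code}
$\lim_ng_{b_1}\circ\dots\circ g_{b_n}(0)\in[-1,1]$. On codes, $g_b$ pushes the symbol
$b$ and $g_b^{-1}$ pops it.

\subsection*{Transitions as affine maps}

Number the pairs (state of $U$, scanned symbol) by positive integers, called
\emph{labels}. A \emph{transition} is a non-halting label together with the symbol
$b'$ in the cell onto which the head is about to move. Number the transitions
$e=1,\dots,m$. Each has a source label $e^-$ and a target label $e^+$, and it writes
some symbol $b$. With $d(b)$ denoting the bit of $b$, put
\[
\begin{array}{llll}
  G_e=(g_b,\,g_{b'}^{-1}), & k_e=d(b), & l_e=-1 & \text{if the head moves right},\\[2pt]
  G_e=(g_{b'}^{-1},\,g_b), & k_e=-d(b'), & l_e=1 & \text{if the head moves left}.
\end{array}
\]
The map $G_e\colon\CC^2\to\CC^2$ updates the codes of the left and right half-tapes.
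The number $k_e+al_e\in[-1,1]$ is the change of $\Theta_a$ at the head. One more real
variable $\nu$ will hold both the label and the balance. Define
\begin{equation}\label{eq:Phi}
  \Phi_e(\sigma,\nu)=\bigl(G_e\sigma,\ \nu+20(e^+-e^-)+k_e+al_e+\varepsilon\bigr),
  \qquad(\sigma,\nu)\in\CC^2\times\R .
\end{equation}
Let $S_e$ be the set of $\sigma\in[-1,1]^2$ whose coordinate popped by $e$ lies in
$g_{b'}([-1,1])$.

An \emph{itinerary} is a sequence $(e_j,\sigma^j,\nu_j)_{j\ge0}$ with
$(\sigma^{j+1},\nu_{j+1})=\Phi_{e_j}(\sigma^j,\nu_j)$. We call it
\begin{itemize}
\item \emph{exact} if $\sigma^j\in S_{e_j}$ and $|\nu_j-20e_j^-|\le1$ for all $j$;
\item \emph{tame} if $\sigma^j\in\Delta^2$ and $|\nu_j-20e_j^-|\le4$ for all $j$.
\end{itemize}

\begin{lemma}\label{lem:itinerary}
If $a\in C$ and $\varepsilon=0$, there is an exact itinerary. If there is a tame
itinerary, then $a\in C$ and $\varepsilon=0$.
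\end{lemma}

\begin{proof}
For the first claim take the run of Proposition~\ref{prop:machine}(a). Let $e_j$ be
its transitions, let $\sigma^j$ be the codes of its half-tapes, and put
$\nu_j=20e_j^-+\Theta_a(p_j)$.

Now take a tame itinerary and put $\beta_j=\nu_j-20e_j^-$. By~\eqref{eq:Phi},
\begin{equation}\label{eq:labels}
  20\,(e_j^+-e_{j+1}^-)=\beta_{j+1}-\beta_j-(k_{e_j}+al_{e_j})-\varepsilon .
\end{equation}
The right side has absolute value at most $10$. So both sides vanish, and
consecutive labels match.

Next fix one of the two stacks, with values $s_j\in\Delta$. Let $b_1\dots b_r$ be the
symbols pushed before time $j$ and not yet popped, the most recent first. We claim
that $s_j\in g_{b_1}\circ\dots\circ g_{b_r}(\Delta)$. This holds when $r=0$, and a
push preserves it. Suppose that $r\ge1$ and that $e_j$ pops $b'$. Then
$s_j=g_{b'}(s_{j+1})$ lies in $g_{b'}(\Delta)\cap g_{b_1}(\Delta)$. So $b'=b_1$
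by~\eqref{eq:disjoint}, and the claim persists.

Thus every pop of a previously written cell returns the symbol that was written. The
other pops concern cells visited for the first time. Use them to define the initial
tape, and fill the unvisited cells arbitrarily. Then $e_0,e_1,\dots$ are the
transitions of an infinite run of $U$. By~\eqref{eq:labels}, its balance differs from
$\beta_j$ by a constant, so it is bounded. Apply Proposition~\ref{prop:machine}(b).
\end{proof}

\subsection*{The equations}

The control variable is $\xi=\exp(h+\ii\theta)\in\CC$. It will travel around the
compact \emph{track} $R=H\cup L_1\cup\dots\cup L_m$, where
\[
  H=\{0\le h\le m+1,\ -\pi\le\theta\le0\},\qquad
  L_e=\{|h-e|\le\tfrac14,\ 0\le\theta\le\pi\}.
\]
The lower part $H$ is a half-annulus. The upper part consists of disjoint
\emph{lanes} $L_e$, one for each transition. A transition is chosen in $H$ and
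executed in its lane.

Define continuous maps $Z_1^*,Z_2^*\colon R\to\CC\setminus\{\pm1\}$ and
$W_0^*,W_1^*\colon R\to\{|W|=1\}$ as follows. On $H$ put $Z_\kappa^*=0$ and
$W_0^*=W_1^*=1$. On $L_e$ the four maps depend only on $\theta$. As $\theta$ goes
from $0$ to $\pi$,
\begin{itemize}
\item $Z^*_\kappa$ runs through a loop whose monodromy is the $\kappa$-th component
  of $G_e$;
\item $W^*_0$ winds $20(e^+-e^-)+k_e$ times around $0$, and $W^*_1$ winds $l_e$
  times.
\end{itemize}
Approximate these maps on $R$ by polynomials $Z_1,Z_2,W_0,W_1$ in $\re\xi$ and
$\im\xi$ with coefficients in $\Q(\ii)$. Take the error smaller than $\frac12$, and
smaller than the distance of $Z_1^*(R)\cup Z_2^*(R)$ from $\{\pm1\}$. Then the
straight-line homotopies from the starred maps to their approximations avoid $\pm1$
and $0$, respectively. On $H$ we have $|Z_\kappa|<\frac12$ and
$|\Arg W_0|,|\Arg W_1|<\frac\pi6$, where $\Arg$ is the principal argument.

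The state is $(\xi,x,u)\in\CC\times\CC^2\times\R=\R^7$. For $\xi\in R$ consider
\begin{equation}\label{eq:system}
\begin{aligned}
  \dot\xi&=\bigl(\ii+v(\xi,x,u)\bigr)\,\xi,\\
  \dot x_\kappa&=\frac{1-2\ii Z_\kappa x_\kappa}{1-Z_\kappa^2}\,\dot Z_\kappa
     \qquad(\kappa=1,2),\\
  \dot u&=\im\frac{\dot W_0}{W_0}+a\,\im\frac{\dot W_1}{W_1}+\varepsilon .
\end{aligned}
\end{equation}
Here $\dot Z_\kappa$, $\dot W_0$ and $\dot W_1$ stand for the polynomials obtained
from the first equation by the chain rule. The \emph{steering} $v$ is a real
polynomial that will be chosen below. In polar form, $\dot\theta=1$ and $\dot h=v$.

To a state with $\xi\in H$ we attach its \emph{content} $(\sigma,\nu)$. Take the
solution of~\eqref{eq:fuchs} on the unit disc that has the value $x_\kappa$ at
$Z_\kappa(\xi)$, and let $c\,\sigma_\kappa$ be its value at $0$. Put
\[
  2\pi\nu=u-\Arg W_0(\xi)-a\Arg W_1(\xi).
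\]
For fixed $\xi$ and $a$, the content is an invertible affine function of $(x,u)$. We
also use the \emph{reading} $w=(\sigma,u/2\pi)$, which does not depend on $a$. It
satisfies
\begin{equation}\label{eq:reading}
  |\nu-u/2\pi|\le\tfrac16 .
\end{equation}

\begin{lemma}[One lap]\label{lem:lap}
For any steering, the following hold along a solution of~\eqref{eq:system}.
\begin{itemize}
\item[(i)] While $\xi\in H$, we have $\dot\sigma=0$ and $\dot\nu=\varepsilon/2\pi$.
\item[(ii)] If $\xi$ goes from $\theta=0$ through $L_e$ and then through $H$ to
  $\theta=2\pi$, the content is transformed by $\Phi_e$.
\end{itemize}
\end{lemma}

\begin{proof}
The equation for $x_\kappa$ says that $x_\kappa(t)$ is the value of a solution
of~\eqref{eq:fuchs} continued along the path $Z_\kappa(\xi(t))$. The equation for $u$
says that $u-\arg W_0-a\arg W_1-\varepsilon t$ is constant, for continuous choices of
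the arguments. This proves (i). For (ii), join both ends of the path
$Z_\kappa(\xi(t))$ to $0$ by segments. The resulting loop is homotopic to
$Z_\kappa^*(\xi(t))$, so it has the prescribed monodromy. The same reasoning gives
the winding numbers of $W_0$ and $W_1$. Finally, the lap takes time $2\pi$.
\end{proof}

No error term appears in this lemma. The steering only has to bring $\xi$ into the
correct lane.

\subsection*{Steering}

We first fix a compact set $Y\subset\CC^2\times\R$, before choosing $v$. Consider all
$a\in[0,1]$ and all states over $H$ whose content satisfies $\sigma\in[-1,1]^2$ and
$|\nu-20e^-|\le1$ for some $e$. Let $Y$ contain their coordinates $(x,u)$. Let it
also contain all values obtained from such a state at the entrance of a lane by
integrating the equations for $x$ and $u$, with $\varepsilon=0$, along a path in that
lane. A lane is compact and simply connected. These values therefore depend only on
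$a$, the initial state and the endpoint of the path, and they do so continuously. So
they are bounded, and $Y$ exists.

Define compact sets $D_e$ and open sets $D_e^+\supset D_e$ by
\[
  D_e=S_e\times[20e^--2,\,20e^-+2],\qquad
  D_e^+=(\intr\Delta)^2\times(20e^--3,\,20e^-+3).
\]
The $D_e$ are pairwise disjoint. Indeed, two transitions with different source labels
have disjoint intervals, and two with the same source label pop different symbols
from the same stack. So there is a continuous $\chi\colon\CC^2\times\R\to\R$ that
equals $e$ on $D_e$. Put
\[
  v^*=(m+1)\,|\sin\theta|\,\bigl(\chi(w)-h\bigr)\ \text{ over }H,\qquad
  v^*=0\ \text{ over the lanes}.
\]
This function is continuous, because $\sin\theta=0$ where the lanes meet $H$. Let $v$
be a polynomial over $\Q$ with $|v-v^*|\le\frac1{100}$ on $R\times Y$.

\begin{lemma}[Following an exact itinerary]\label{lem:follow}
Let $\varepsilon=0$, and let $(e_j,\sigma^j,\nu_j)$ be an exact itinerary. Start
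\eqref{eq:system} at $\theta=-\pi$, $h=e_0$, with content $(\sigma^0,\nu_0)$. The
solution exists for all $t\ge0$ and stays in $R\times Y$. During its $j$-th crossing
of $H$ $(j\ge0)$ we have $\frac12\le h\le m+\frac12$ and $w\in D_{e_j}$. During the
following upper half-lap, endpoints included, $|h-e_j|\le\frac18$.
\end{lemma}

\begin{proof}
Suppose that the $j$-th crossing starts with $\frac78\le h\le m+\frac18$ and content
$(\sigma^j,\nu_j)$. Write $e=e_j$. As long as $\xi$ stays in $H$ and then in $L_e$,
we have $(x,u)\in Y$. Over $H$ the content is constant, so $w\in D_e$
by~\eqref{eq:reading}, and
\[
  \bigl|\dot h+(m+1)\,|\sin\theta|\,(h-e)\bigr|\le\tfrac1{100}.
\]
Over the lane, $|\dot h|\le\frac1{100}$. By variation of constants, over $H$ the
variable $h$ stays within $\pi/100$ of the segment joining its initial value to $e$.
Since $\int_{-\pi}^0|\sin\theta|\,d\theta=2$, on the upper half-lap
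\[
  |h-e|\le m\exp(-2m-2)+\tfrac{2\pi}{100}<\tfrac18 .
\]
So the solution crosses $H$ and $L_e$ without leaving them. By Lemma~\ref{lem:lap} it
starts the next crossing with content $(\sigma^{j+1},\nu_{j+1})$, and the induction
continues.
\end{proof}

\subsection*{The polynomial family}

\begin{proposition}\label{prop:P}
There are polynomial fields $P_0,P_1,P_2$ over $\Q$ on $\R^7$, a compact set $K$ and
an open set $O\supset K$, such that $P_{a,\varepsilon}=P_0+aP_1+\varepsilon P_2$ has
the following properties for $(a,\varepsilon)\in[0,1]^2$.
\begin{itemize}
\item[(i)] If $a\in C$, then $P_{a,0}$ holds.
\item[(ii)] If $a\notin C$ or $\varepsilon>0$, then $P_{a,\varepsilon}$ leaks.
\item[(iii)] $P_{a,0}$ is annihilated by a closed, nowhere vanishing $1$-form on $O$.
\end{itemize}
\end{proposition}

\begin{proof}
Multiply the right side of~\eqref{eq:system} by
$|1-Z_1^2|^2\,|1-Z_2^2|^2\,|W_0|^2\,|W_1|^2$. The result is a polynomial family
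$P_{a,\varepsilon}$ of the required form. On $R$ the factor lies between two positive
constants. So over $R$, the field $P_{a,\varepsilon}$ and the
system~\eqref{eq:system} have the same forward orbits up to parametrization. Let
\[
  O=\bigl(\intr R\times\CC^2\times\R\bigr)\setminus
    \bigcup_{e=1}^m\bigl\{\theta=0,\ |h-e|\le\tfrac14,\ w\notin D_e^+\bigr\}.
\]
The removed sets are closed, so $O$ is open. Let $K$ be the closure of the union of
all orbits given by Lemma~\ref{lem:follow}, over all $a$ and all exact itineraries.
It is a compact subset of $R\times Y$.

We check that $K\subset O$. A point of $K$ with $\sin\theta\ne0$ lies in $O$ by the
bounds on $h$ in Lemma~\ref{lem:follow}. Consider a point of $K$ with $\theta=0$ or
$\theta=\pi$. The speed of~\eqref{eq:system} is bounded on $R\times Y$, uniformly in
$a$, and $\dot\theta=1$. Our point is therefore a limit of points of the orbits that
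have exactly the same $\theta$. By Lemma~\ref{lem:follow}, it satisfies
$|h-e|\le\frac18$ for some $e$, and also $w\in D_e$ if $\theta=0$. So it lies in $O$.

Part (i) follows from Lemmas~\ref{lem:itinerary} and~\ref{lem:follow}. For (ii),
suppose a forward orbit lies in $O$. It makes infinitely many laps. At its $j$-th
passage through $\theta=0$ it enters a lane $L_{e_j}$, and it stays in this lane
until $\theta=\pi$ because the lanes are disjoint. At the entrance $w\in D_{e_j}^+$,
by the definition of $O$. By~\eqref{eq:reading} and Lemma~\ref{lem:lap}, the contents
at these passages form a tame itinerary. Lemma~\ref{lem:itinerary} gives $a\in C$ and
$\varepsilon=0$. For (iii), take $du-d\arg W_0-a\,d\arg W_1$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We first prove (S) and (U) of Theorem~\ref{thm:pencil}. Take the family of
Proposition~\ref{prop:P}. If $N>8$, add $N-8$ variables with zero derivative, and
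replace $K$ and $O$ by $K\times\{0\}$ and $O\times\R^{N-8}$. The three properties in
that proposition are preserved. Let $X_{a,\varepsilon}$ be the family given by
Proposition~\ref{prop:trap}.

If $a\notin C$ or $\varepsilon>0$, then $P_{a,\varepsilon}$ leaks. So
$X_{a,\varepsilon}$ is simple, and it is structurally stable by
Lemma~\ref{lem:simple}. This is (S).

If $a\in C$, then $\Omega(X_{a,0})$ contains the poles and a nonempty compact
invariant set $\Lambda$ that avoids them and is not hyperbolic. A simple field has no
nonempty compact invariant set that avoids its equilibria. Hence $X_{a,0}$ is not
topologically equivalent to a simple field. But it is the limit of the simple fields
$X_{a,\varepsilon}$ as $\varepsilon\downarrow0$. This proves (U).

Now let $\mathcal E\subset\{1,2,\dots\}$ be the halting set, which is recursively
enumerable and undecidable. Apply the above to the effectively closed set
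\[
  C=[0,1]\setminus\bigcup_{n\in\mathcal E}\bigl(2^{-n-1},\,2^{-n+1}\bigr).
\]
We have $2^{-n}\notin C$ exactly when $n\in\mathcal E$. Therefore
\begin{equation}\label{eq:final}
  n\in\mathcal E\iff X_0+2^{-n}X_1\text{ is structurally stable}.
\end{equation}
Here $X_0$ and $X_1$ are two fixed fields over $\Q$, so the field on the right is
computable from $n$. Let $D$ bound the degrees of $X_0,X_1,X_2$. Then
\eqref{eq:final} reduces the halting problem to structural stability in degree at
most $D$.

For $n\in\mathcal E$ the field is simple, so it has all the other properties listed
in the Main Theorem. For $n\notin\mathcal E$ its nonwandering set is not hyperbolic,
so it is neither Axiom~A nor Morse--Smale. It is not $\Omega$-stable either: its
nonwandering set is larger than the set of poles, whereas that of
$X_{2^{-n},\varepsilon}$ equals this finite set for all $\varepsilon\in(0,1]$. So
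\eqref{eq:final} holds for each of these properties. \qed

\paragraph{Where the eight dimensions go.} Two carry the control variable $\xi$, and
four carry the half-tapes $x_1,x_2$. One, $u$, carries the label and the balance. The
last is the height $\eta$, which sends every orbit that stops computing to the sink.

\section{Bifurcation sets are effectively closed}\label{sec:converse}

We now prove the converse part of Theorem~\ref{thm:pencil}. A field is
\emph{Kupka--Smale} if its equilibria and periodic orbits are hyperbolic and their
stable and unstable manifolds meet transversally. We use two known results about
$C^1$ fields on a closed manifold.

\begin{fact}\label{fact:stability}
(a) A structurally stable field satisfies Axiom~A and the strong transversality
condition~\cite{Hay97}. (b) A field in the $C^1$-interior of the set of Kupka--Smale
fields satisfies these two conditions~\cite{Gan98,Toy01}, and is therefore
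structurally stable~\cite{Rob75}.
\end{fact}

For a covector $p$ at $x$, put $p_t=p\circ D\varphi_t(x)^{-1}$, where $\varphi_t$ is
the flow of $X$. This evolution preserves the condition $p(X)=0$. The next lemma is
the analogue for flows of a criterion of Ma\~n\'e~\cite{Man77}. We claim no novelty
for it and include the proof for convenience.

\begin{lemma}\label{lem:criterion}
A $C^1$ field $X$ on a closed Riemannian manifold is structurally stable if and only
if there is an integer $T$ such that
\begin{equation}\label{eq:criterion}
  \max_{|t|\le T}|p_t|>2\quad\text{for every unit covector $p$ with }p(X)=0 .
\end{equation}
For fixed $T$, this condition is $C^1$-open.
\end{lemma}

\begin{proof}
Openness follows from compactness of the unit cotangent bundle and continuous
dependence of $D\varphi_t$ on $X$. Call $p\ne0$ \emph{bad} if $p(X)=0$ and
$\sup_{t\in\R}|p_t|<\infty$. If there is no bad covector, compactness
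gives~\eqref{eq:criterion} for some $T$. Conversely, applying~\eqref{eq:criterion}
repeatedly shows that there is no bad covector.

Let $X$ be structurally stable. By Fact~\ref{fact:stability}(a), each tangent space
is spanned by $X$ and the tangent spaces of a strong stable and a strong unstable
manifold. A vector $V$ in one of the latter satisfies $D\varphi_tV\to0$ as
$t\to+\infty$ or as $t\to-\infty$. Since $p(V)=p_t(D\varphi_tV)$, a bad covector
would vanish on the whole tangent space. So there is none.

Now assume~\eqref{eq:criterion}. An eigenvalue on the imaginary axis at an
equilibrium would give a bad covector. So would an eigenvalue of modulus one of a
linearized Poincar\'e map. Hence all equilibria and periodic orbits are hyperbolic.
Suppose that a stable and an unstable manifold of such orbits meet non-transversally.
Then some $p\ne0$ annihilates both tangent spaces, and in particular $X$. Covectors
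conormal to the stable manifold of a hyperbolic orbit decay in forward time, and
those conormal to an unstable manifold decay in backward time. So $p$ would be bad.
Thus \eqref{eq:criterion} implies that $X$ is Kupka--Smale. By openness the same
holds for all nearby fields, and Fact~\ref{fact:stability}(b) applies.
\end{proof}

Let $X_0,X_1$ be polynomial fields over $\Q$ on a sphere. For an integer $T$ and a
compact interval $J\subset\R$ with rational endpoints, put
\[
  \mu(J,T)=\min_{a\in J}\ \min_{|p|=1}\
  \max\Bigl\{\,|p(X_0+aX_1)|,\ \max_{|t|\le T}|p_t|-2\Bigr\},
\]
where $p_t$ refers to the flow of $X_0+aX_1$. Condition~\eqref{eq:criterion} holds
for all $a\in J$ exactly when $\mu(J,T)>0$. This number can be computed to any
precision. Indeed, the coefficients give bounds for the fields and their derivatives
near the sphere. Gronwall's inequality then gives error bounds for numerical
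integration of the flow and its variational equation, and a Lipschitz constant for
the function being minimized.

We can therefore enumerate the pairs $(J,T)$ with $\mu(J,T)>0$. By
Lemma~\ref{lem:criterion}, the interiors of the intervals so obtained cover exactly
the structurally stable parameters. This completes the proof of
Theorem~\ref{thm:pencil}. \qed

\begin{remark}
With $X_1=0$, the same procedure shows that the structurally stable polynomial fields
over $\Q$ on $\Sph^N$ form a recursively enumerable set. By~\eqref{eq:final}, for
$N\ge8$ the decision problem is thus many-one equivalent to the halting problem.
\end{remark}

\section{Lowering the degree to two}\label{sec:quadratic}

Introducing monomials as new variables makes any polynomial system
quadratic~\cite{Ker81}. To control all orbits, we make the variety on which the new
variables have their intended values attracting. A device of the same kind is used
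in~\cite{SLL26} to pass to homogeneous cubic fields.

\begin{theorem}[Quadratic fields]\label{thm:quadratic}
Let $C\subset[0,1]$ be effectively closed. There are an integer $n$, a domain
$\mathcal D\subset\R^n$ that is the image of $\Ball^n$ under a polynomial
automorphism over $\Q$, and fields $Y_0,Y_1$ over $\Q$ of degree at most two, with
the following property. For $a\in[0,1]$ the field $Y_0+aY_1$ points strictly into
$\mathcal D$, and it is structurally stable on $\mathcal D$ if and only if
$a\notin C$. In particular, structural stability of quadratic fields on a fixed
domain is undecidable.
\end{theorem}

\begin{proof}
\emph{Construction.} Let $X=X_{a,\varepsilon}$ be the family of
Theorem~\ref{thm:pencil} on $\Ball^8$, of degree at most $D\ge2$. Take a variable
$z_\alpha$ for each multi-index with $1\le|\alpha|\le D$, and identify those with
$|\alpha|=1$ with $y_1,\dots,y_8$. The derivative of $y^\alpha$ along $X$ has degree
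less than $2D$. It can therefore be written as $Q_\alpha\bigl((y^\beta)_\beta\bigr)$,
where $Q_\alpha$ has degree at most two and depends affinely on $(a,\varepsilon)$,
with rational coefficients. For $|\alpha|\ge2$ choose a factorization
$y^\alpha=y_{i(\alpha)}y^{\alpha'}$. With a large integer $L$, define
$Y_{a,\varepsilon}=Y_0+aY_1+\varepsilon Y_2$ by
\[
  \dot z_\alpha=Q_\alpha(z)\quad(|\alpha|=1),\qquad
  \dot z_\alpha=Q_\alpha(z)-L\bigl(z_\alpha-y_{i(\alpha)}z_{\alpha'}\bigr)
  \quad(|\alpha|\ge2).
\]

\emph{Attraction.} Put $f_\alpha=8^{-|\alpha|}(z_\alpha-y^\alpha)$, which is zero for
$|\alpha|=1$, and $f=(f_\alpha)_{|\alpha|\ge2}$. The map $z\mapsto(y,f)$ is a
polynomial automorphism. Let $\mathcal D=\{|y|^2+|f|^2\le1\}$. On $\mathcal D$,
\[
  \dot y=X(y)+O(|f|),\qquad
  \dot f_\alpha=-L\bigl(f_\alpha-\tfrac18y_{i(\alpha)}f_{\alpha'}\bigr)+O(|f|),
\]
with constants independent of $L$, $a$ and $\varepsilon$. Each multi-index occurs as
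$\alpha'$ at most eight times, so
$\frac18\sum_\alpha|f_\alpha||f_{\alpha'}|\le\frac12|f|^2$. Hence, for some $B$
independent of $L$, $a$ and $\varepsilon$,
\[
  \langle f,\dot f\rangle\le(B-L/2)\,|f|^2,\qquad
  \langle y,\dot y\rangle\le\langle y,X(y)\rangle+B|f| .
\]
Since $X$ points strictly inwards for all parameters, there is $\gamma>0$ such that
the last expression is negative on $\partial\mathcal D\cap\{|f|\le\gamma\}$. Choose
$L>2B$ so large that the sum of the two bounds is negative on the rest of
$\partial\mathcal D$ as well. Then $Y_{a,\varepsilon}$ points strictly into
$\mathcal D$, and $f$ decays exponentially along all orbits. The set $\{f=0\}$ is
invariant and carries the flow of $X$.

\emph{The two cases.} Suppose $X$ is simple. The linearization of
$Y_{a,\varepsilon}$ at the origin is block triangular with stable diagonal blocks, so
the origin is a hyperbolic sink. Every $\omega$-limit set is a nonempty compact
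invariant subset of $\{f=0\}$, so it contains the origin. Hence every orbit converges
to the origin, and $Y_{a,\varepsilon}$ is simple.

If $a\in C$, then $Y_{a,0}$ has a nonempty compact invariant set that avoids the
origin, and it is the limit of the simple fields $Y_{a,\varepsilon}$. As in
Section~\ref{sec:proof}, it is not structurally stable.
\end{proof}

\end{document}
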